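\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Zz}{\mathbf Z}
\newcommand{\Rr}{\mathbf R}
\newcommand{\Ff}{\mathbf F}
\newcommand{\PSL}{\mathrm{PSL}_2}
\newcommand{\supp}{\operatorname{supp}}
\def\mn{\medskip\noindent}

\begin{document}
\title{The possible limiting behaviors of the distance\\ of a random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\textbf{Abstract}}

\mn Berestycki and Durrett asked which behaviors are possible for the distance of a random walk from its starting point. We find all the deterministic scaling limits on finite vertex-transitive graphs. They are exactly the functions of the first Baire class that preserve the triangle inequality, and each of them occurs on Cayley graphs of degree 7. We then show that every function $f$ that preserves the triangle inequality, and has growth exponents strictly between $1/2$ and $1$, is the exact rate of escape on some infinite group: the distance at time $t$ divided by $f(t)$ tends to 1. Earlier constructions prescribed the mean distance up to multiplicative constants.

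\mn\textbf{Keywords} random walk, phase transition, rate of escape, Cayley graph, metric transform

\section{Introduction}

Let $D_t$ be the graph distance between the positions at times $0$ and $t$ of a continuous time simple random walk. Berestycki and Durrett \cite{bd1,bd2} computed the scaling limit of $D_t$ for random transpositions, the hypercube, adjacent transpositions and random 3-regular graphs. Some of these limits are smooth and some have a phase transition, and in \cite[Section 1.4]{bd2} they proposed a systematic study of what can happen. More examples have been worked out since, among them Ramanujan graphs \cite{lp} and the giant component of a random graph \cite{blps}.

For a single infinite group, the corresponding question is usually attributed to Vershik: which functions are rates of escape? After work of Erschler \cite{ersch} and of Amir and Vir\'ag \cite{av}, the following answer was given by Brieussel and Zheng \cite{bz}.

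\mn\textbf{Theorem 0.} \emph{Suppose that $f(1)=1$ and that $f(t)/\sqrt t$ and $t/f(t)$ are nondecreasing. Then there is a finitely supported symmetric random walk on a finitely generated group with $C^{-1}f(t)\le ED_t\le Cf(t)$ for $t\ge1$. The constant $C$ is universal.}

\medskip An estimate up to constants does not detect a phase transition, and does not say whether $D_t$ is concentrated. In this paper we solve both problems at the level of exact asymptotics.

\subsection{Finite graphs}

We say that $f:(0,\infty)\to[0,\infty)$ is the \emph{profile} of a sequence of graphs at the scales $(T_n,L_n)$ if
$$D^n_{tT_n}/L_n\to_p f(t)\quad\hbox{for every }t>0,$$
where $\to_p$ is convergence in probability. We always put $f(0)=0$. The function $f$ is a \emph{metric transform} if
\begin{equation}\label{tri}
f(x)\le f(y)+f(z)\quad\hbox{whenever}\quad |y-z|\le x\le y+z .
\end{equation}
See \cite{cor} for background on these functions. Recall that a function is of the \emph{first Baire class} if it is a pointwise limit of continuous functions.

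\begin{theorem}\label{finite}
Let $\delta>0$, $T_n\to\infty$ and $T_n^{1/2+\delta}\le L_n\le T_n^{1-\delta}$. The following are equivalent.

(i) $f$ is the profile of some sequence of finite vertex-transitive graphs, of any degrees and at any scales.

(ii) $f$ is a metric transform of the first Baire class.

(iii) $f$ is the profile of a sequence of finite Cayley graphs of degree $7$ at the scales $(T_n,L_n)$.
\end{theorem}

Nonnegative concave functions satisfy (\ref{tri}). So does every function with values in $[1,2]$. Hence, even in bounded degree, a profile can be nowhere differentiable, can decrease, or can jump at a dense set of times.

\subsection{Infinite groups}

On any Cayley graph $t\mapsto ED_t$ is a metric transform, as we check in Section 2. The next result shows that between the diffusive and the linear regimes there is no other constraint.

\begin{theorem}\label{infinite}
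Let $f$ be a metric transform. Suppose that for some $1/2<a\le a'<1$ and $c,C>0$,
\begin{equation}\label{growth}
cx^{a}\le f(xt)/f(t)\le Cx^{a'}\quad\hbox{for all }x,t\ge1 .
\end{equation}
Then there is an infinite Cayley graph of degree $7$ on which $D_t/f(t)\to1$ in $L^1$ as $t\to\infty$.
\end{theorem}

Thus a function satisfying (\ref{growth}) is asymptotic to $ED_t$ on some group if and only if it is asymptotic to a metric transform. In particular, for each $a\in(1/2,1)$ there is a group with the law of large numbers $D_t/t^a\to_p1$. A law of large numbers with sublinear normalization was proved earlier by Erschler and Zheng \cite{ez} for lamplighter groups over $\Zz^2$.

The mean distance need not be asymptotically monotone. Let $\psi(t)=\min(2t,\max(3-t,1))$ and $f(t)=\sum_{k\ge0}B^{ak}\psi(t/B^k)$. This is a metric transform of order $t^a$, and $f(2B^k)/f(B^k)$ is close to $1/2$ for all $k$ when $B$ is large. So there is a group on which the walk loses almost half of its distance infinitely often. By (\ref{tri}), $ED_t\ge ED_s/2$ for $t\ge s$, so the factor $1/2$ is sharp.

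Both theorems also hold in discrete time, since the number of jumps by time $t$ is $t+O(\sqrt t)$.

\subsection{Idea of the construction}

A lamplighter walks on a cycle with $m$ lamps. Each lamp contains a vector $v$ whose norm grows linearly and so records the elapsed time. It also contains a vector $u$, which changes only when the lamplighter goes all the way around the cycle. The random walk does this rarely, but a geodesic can do it all the time. We divide by a lattice that allows a value of $v$ recording time $t$ to be traded for a value of $u$ that takes $f(t)$ steps to produce. Condition (\ref{tri}) ensures that nothing is gained by combining several trades.

Two devices come from Brieussel \cite{br} and Brieussel and Zheng \cite{bz}: slowing a walk down by placing the generators of the lamp group far apart, and joining scales in a diagonal product. Olshanskii and Osin \cite{oo} used long words in a wreath product to prescribe a length function up to constants. The new ingredients are the lattice and the matching upper and lower bounds on the distance.

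\mn\textbf{Open Problem.} Our results do not cover the boundary scales $L_n\asymp\sqrt{T_n}$ and $L_n\asymp T_n$. In particular they do not identify the profiles of bounded degree transitive expanders, and they do not address the conjecture that such graphs have cutoff, for which see \cite{lp}. Is the distance on these graphs always concentrated at the scale of the mixing time?

\section{Metric transforms}

\begin{proof}[Proof that (i) implies (ii)]
The sides of a triangle can be written as $t_1+t_2$, $t_1+t_3$, $t_2+t_3$ with $t_i\ge0$. Run three independent walks for times $t_1,t_2,t_3$ from one uniformly chosen vertex. By reversibility and transitivity, the distance between the $i$th and $j$th endpoints has the law of $D_{t_i+t_j}$. Rescaling and using the triangle inequality gives (\ref{tri}). Moreover $\arctan f(t)$ is the limit of the continuous functions $E\arctan(D^n_{tT_n}/L_n)$, so $f$ is of the first Baire class.
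\end{proof}

On a Cayley graph, the same argument with three walks from the identity shows that $ED_t$ is a metric transform.

Condition (\ref{tri}) says that $x\mapsto f(|x|)$ is subadditive on the Euclidean plane. It follows that the class of metric transforms is closed under sums, under taking the minimum with a positive constant, and under the operation
$$f^{(\lambda)}(t)=\inf_{s\ge0}\{f(s)+\lambda|t-s|\}.$$
The function $f^{(\lambda)}$ is $\lambda$-Lipschitz on $[0,\infty)$ and is at most $f$. For instance $\psi=h^{(2)}$, where $h(t)=\min(2,\max(3-t,1))$ for $t>0$. A segment of length $t$ can be spanned by $\max(2,\lceil t/s\rceil)$ steps of length $s$, so
\begin{equation}\label{span}
f(t)\le(2+t/s)f(s).
\end{equation}

\begin{lemma}\label{baire}
A metric transform of the first Baire class is a pointwise limit of metric transforms that are Lipschitz on $[0,\infty)$.
\end{lemma}

\begin{proof}
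The sets $\{f<b\}$ and $\{f>b\}$ are countable unions of compact subsets of $(0,\infty)$. So there are compact sets $A_i,B_i$ and numbers $a_i$ and $b_i>0$ with
$$f(t)=\sup\{a_i:t\in A_i\}=\inf\{b_i:t\in B_i\},$$
and with $f>a_i$ on $A_i$. For $x\in\Rr^2$ let $g_{n,\lambda}(|x|)$ be the infimum of $\sum_sb_{i_s}+\lambda|x-\sum_sx_s|$ over finite, possibly empty, families with $i_s\le n$ and $|x_s|\in B_{i_s}$. This is a $\lambda$-Lipschitz metric transform, and it is at most $b_i$ on $B_i$ for $i\le n$.

As $\lambda\to\infty$, $g_{n,\lambda}(|x|)$ increases to a limit that is at least $f(|x|)$. Indeed, if the limit is finite then nearly optimal families have boundedly many terms. Along a subsequence they converge to a family with $\sum x_s=x$, for which $f(|x|)\le\sum b_{i_s}$. By compactness we can therefore choose $\lambda_n$ with $g_{n,\lambda_n}>a_i$ on $A_i$ for all $i\le n$. Then $g_{n,\lambda_n}\to f$.
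\end{proof}

\section{Random walk on finite Cayley graphs}

Since (iii) obviously implies (i), it remains to prove that (ii) implies (iii). From now on each of the seven generators is applied at rate 1. This speeds up time by a factor of 7, which does not affect the hypotheses on $f$. We write $\|\cdot\|$ for the $\ell^1$ norm, and $c,C$ for positive constants that may change from line to line.

\subsection{A lattice of shortcuts}

Let $p\ge5$ be prime, $M=p+1$ and $H=\PSL(\Ff_p)$. The group $H$ acts transitively on the projective line, and hence on $\Rr^M$ by permuting coordinates. For $\xi\in\Rr^M$ let $|\xi|$ be the $\ell^1$ distance from $\xi$ to $\Zz^M$.

Put $J=M^M$ and fix distinct primes $p_1,\dots,p_J\ge JM(M+1)$. Let $\Omega$ be the product of the projective lines over the fields $\Ff_{p_i}$. The group $Q_0=H\times\prod_i\PSL(\Ff_{p_i})$ acts transitively on $I=H\times\Omega$, and acts on $\Rr^M$ through $H$.

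\begin{lemma}\label{lattice}
There is an integer $d=d(p)$ with the following property. Let $\varphi:\Rr^M\to[0,\infty)$ be even, subadditive and $H$-invariant, with $\varphi(\xi)\le|\xi|$. Then there is a $Q_0$-invariant lattice $\Lambda\subset\Rr^I\oplus\Rr^M$, containing $0\oplus\Zz^M$ and $d(\Zz^I\oplus\Zz^M)$ and contained in $d^{-1}(\Zz^I\oplus\Zz^M)$, such that:

(a) $\varphi(v)\le\|u\|+1$ for every $(u,v)\in\Lambda$;

(b) for every $\xi\in\Rr^M$ there is $(u,v)\in\Lambda$ with $\|\xi+v\|_\infty\le1/M$ and $\|u\|\le\varphi(\xi)+3$.
\end{lemma}

\begin{proof}
Note that $\varphi$ is $\Zz^M$-periodic and at most $M/2$. List the $J$ points of $M^{-1}\Zz^M/\Zz^M$, and choose $x_i\in(p_i+1)^{-1}\Zz^M$ within $1/(2M)$ of the $i$th point in each coordinate. Let $\kappa_i=\lceil\varphi(x_i)\rceil+1$.

For $h\in H$ and a point $e$ of the $i$th projective line, let $u_{i,h,e}\in\Rr^I$ equal $\kappa_i(p_i+1)/|\Omega|$ on $\{h\}\times\{\omega:\omega_i=e\}$ and 0 elsewhere. Its norm is $\kappa_i$. Let $\Lambda'$ be the group generated by $0\oplus\Zz^M$ and the vectors $(u_{i,h,e},-hx_i)$. It is $Q_0$-invariant, and it satisfies (b) by the choice of the $x_i$.

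To prove (a) for $\Lambda'$, we may assume $\|u\|\le M$. Let $n_{i,h}(e)$ be the coefficients of $(u,v)$. Choose $\omega\in\Omega$ uniformly and put $Z_{i,h}=\kappa_i(p_i+1)n_{i,h}(\omega_i)$. For fixed $h$ these variables are independent, and
$$\|u\|=\sum_hE\Big|\sum_iZ_{i,h}\Big| .$$
Subtract an integer median from each function $n_{i,h}$, obtaining $n'_{i,h}$ and $Z'_{i,h}$. With $\nu_{i,h}=\sum_e|n'_{i,h}(e)|$ we have $E|Z'_{i,h}|=\kappa_i\nu_{i,h}$. Since $(p_i+1)x_i\in\Zz^M$, the subtraction does not change $v$ modulo $\Zz^M$. Therefore
$$\varphi(v)\le\sum_{i,h}\kappa_i\nu_{i,h}=\sum_{i,h}E|Z'_{i,h}| .$$

A median minimizes the mean absolute deviation, so conditioning on the other coordinates of $\omega$ gives $\kappa_i\nu_{i,h}\le\|u\|\le M$. Thus $\sum_iP(Z'_{i,h}\ne0)\le\sum_iM/p_i\le\eps$, where $\eps=1/(M+1)$. Fix $h$ and write $\sum_iZ_{i,h}=B+\sum_iZ'_{i,h}$ with $B$ constant. Keeping only the outcomes in which at most one $Z'_{i,h}$ is nonzero,
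\begin{align*}
E\Big|\sum_iZ_{i,h}\Big|&\ge(1-\eps)\Big(|B|+\sum_i\big(E|Z'_{i,h}|-|B|P(Z'_{i,h}\ne0)\big)\Big)\\
&\ge(1-\eps)\sum_iE|Z'_{i,h}| .
\end{align*}
Hence $\varphi(v)\le\|u\|/(1-\eps)\le\|u\|+1$.

It remains to enlarge $\Lambda'$ to a lattice of full rank. The quotient $A=|\Omega|^{-1}(\Zz^I\oplus\Zz^M)/\Lambda'$ is a finitely generated abelian group, so $\bigcap_ddA=0$. Only finitely many of its elements have a representative with $\|u\|\le M$. Choose a multiple $d$ of $|\Omega|$ such that none of them, other than 0, lies in $dA$. Then $\Lambda=\Lambda'+d(\Zz^I\oplus\Zz^M)$ contains no new vector with $\|u\|\le M$, so it satisfies (a). There are finitely many possibilities for $(\kappa_i)$, so one $d$ serves for all $\varphi$.
\end{proof}

\subsection{The group}

Fix $\zeta\le1/100$ with $1/\zeta$ an integer, and put $\eta=\zeta^2$. Choose primes $p=p(T)$ that increase to infinity so slowly that, for large $T$,
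\begin{equation}\label{slow}
d|Q_0|\le\log T\quad\hbox{and}\quad p(T^{\log T})\le2p(T).
\end{equation}
A \emph{level} is built from a large number $T$ and a metric transform $F$ that is $\lambda$-Lipschitz on $[0,\infty)$, where
\begin{equation}\label{range}
T^{-1/2+3\zeta}\le\lambda\le T^{-3\zeta}.
\end{equation}
Its parameters are as follows.
\begin{itemize}
\item $k$ and $l$ are the largest powers of 2 not exceeding $T^\eta$ and $T^\zeta$.
\item $N\asymp T^{4\eta}$ is a multiple of $2d$.
\item $m$ is the largest multiple of $2l$ not exceeding $N/\lambda$.
\item $K=r(r^2-1)/8$, where the prime $r$ is chosen so that $K\asymp T/(m^2\sqrt p)$.
\end{itemize}
For large $T$ we have
\begin{equation}\label{par}
\lambda\le N/m\le2\lambda,\quad T^{3\zeta}\le m\le T^{1/2},\quad K\ge T^{5\zeta},\quad mKN\asymp\lambda T/\sqrt p .
\end{equation}
Let $\Lambda$ be the lattice given by Lemma \ref{lattice} for
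$$\varphi(\xi)=\frac{F(Km^2|\xi|)}{mKN}.$$
This function is subadditive by (\ref{tri}), and $\varphi(\xi)\le|\xi|$ because $\lambda\le N/m$.

The group $\PSL(\Ff_r)$ has order $4K$. It contains distinct commuting involutions $\gamma$ and $\gamma_1$, and they are conjugate. Take the abelian group generated by symbols $[g]$, $g\in\PSL(\Ff_r)$, with relations $[g\gamma]=[g]$ and $[g\gamma_1]=-[g]$. This is $\Zz^K$, and left multiplication permutes its $2K$ signed basis vectors transitively. The element $\gamma$ fixes $[1]$, and it negates $[g]$ if $g^{-1}\gamma g=\gamma_1$.

Let $Q=Q_0\times\PSL(\Ff_r)$ act on $\mathcal A=(\Zz^I\oplus\Zz^M)\otimes\Zz^K$. We write elements of $\mathcal A$ as $(u,v)$, with \emph{blocks} $(u_b,v_b)$, $1\le b\le K$. Signed basis vectors will be called \emph{units}. The group $Q$ is transitive on the units of type $u$ and on those of type $v$. Choose a unit $\tau$ of type $u$ and a unit $\chi$ of type $v$ with
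$$\gamma\cdot\tau=\tau,\qquad\gamma\cdot\chi=-\chi .$$
In $\mathcal A\rtimes Q$ the element $\gamma'=\chi\gamma$ is an involution, $\gamma'\gamma=\chi$, and $\tau$ commutes with $\gamma$ and $\gamma'$.

The group $Q$ is a congruence quotient of $\PSL(\Zz)$. Let $\alpha,\beta\in Q$ be the images of the standard generators of orders 2 and 3. By Selberg's theorem \cite[Section 4.4]{lub}, the Cayley graphs of the congruence quotients with respect to these generators have a uniform spectral gap. In particular $Q$ has diameter $O(\log T)$.

Call a word in $\alpha,\beta$, or in $\gamma,\gamma'$, \emph{balanced} if the exponent sum of each letter is a multiple of its order. In each factor of $Q$, every element is a product of four elementary matrices, and these are commutators. So every element of $Q$ is represented by a balanced word of length $O(\log T)$.

Now consider words in the seven letters $s^{\pm1},\alpha,\beta^{\pm1},\gamma,\gamma'$. A word moves a lamplighter on $\Zz$, starting from 0. It also changes $m$ lamps $(u_y,v_y,q_y)\in\mathcal A\rtimes Q$, $y\in\Zz/m\Zz$, which start at the identity and are always multiplied on the right. When the lamplighter is at $z$:
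\begin{itemize}
\item $s$ multiplies lamp $z$ by $\tau$ and moves the lamplighter to $z+1$, and $s^{-1}$ is the inverse operation;
\item $\gamma$, $\gamma'$, $\alpha$ and $\beta^{\pm1}$ multiply the lamps $z$, $z-l$, $z-m/2$ and $z-m/2-k$, respectively, by the element of the same name.
\end{itemize}
So, modulo $m$, lamp $y$ has two \emph{work sites} $y$ and $y+l$, and two \emph{switch sites} $y+m/2$ and $y+m/2+k$. Crossing its \emph{edge} $(y,y+1)$ adds $\pm q_y\tau$ to $u_y$.

Identify two words if they give the same position modulo $m$ and the same lamps modulo $N\Lambda\otimes\Zz^K$. The result is a finite group $G$, a subgroup of a wreath product over $\Zz/m\Zz$, whose Cayley graph has degree 7. The notation $u_y(w),v_y(w)$ always refers to the vectors produced by the word $w$ before this identification. All vectors of $N\Lambda\otimes\Zz^K$ have even coordinates. Let $X_t$ be the word formed by the steps of the walk up to time $t$.

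\subsection{Proof of the lower bound}

\begin{lemma}\label{cross}
If a word has $S$ letters $s^{\pm1}$, then $\|u_y\|\le S/(m-k)+2$ for all $y$, and $\sum_y\|v_y\|$ is at most the number of letters $\gamma'$. For $x\ge1$, with probability at least $1-e^{-x}$,
$$\|u_y(X_t)\|+|\supp v_y(X_t)|\le C(t/m^2+x)\quad\hbox{for all }y.$$
\end{lemma}

\begin{proof}
Each letter $\gamma'$ adds one unit to one $v_y$. Cut the path of the lamplighter at its visits to the switch sites of $y$. On each piece $q_y$ changes only by factors $\gamma$, so $q_y\tau$ is constant and $q_y\chi$ is constant up to sign. A piece therefore adds $0$ or $\pm q_y\tau$ to $u_y$, and changes at most one coordinate of $v_y$. Except for the first and last pieces, it can change $u_y$ only by traveling from one switch site to another at distance $m-k$. This proves the first sentence.

A piece other than the first and last that changes $u_y$ or $v_y$ contains a displacement of at least $m/4$. So the number of such pieces is at most the number $V$ of successive displacements by $m/8$ completed by time $t$. The duration $\vartheta$ of one such displacement satisfies $Ee^{-\vartheta/m^2}\le e^{-c}$. Hence $P(V\ge n)\le e^{t/m^2-cn}$.
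\end{proof}

The next lemma says that a typical block of $v_y$ records the time.

\begin{lemma}\label{clock}
Fix $\Theta$. If $T$ is large and $t\le\Theta T$, then with probability at least $1-\exp(-T^{4\zeta})$,
\begin{equation}\label{read}
\Big|mN\sum_b\varphi\big(v_{y,b}(X_t)/N\big)-F(t)\Big|\le C\lambda Tp^{-1/4}\quad\hbox{for all }y.
\end{equation}
\end{lemma}

\begin{proof}
Fix $y$ and put $\xi_b=v_{y,b}(X_t)/N$. Since $F$ is $\lambda$-Lipschitz and $Km^2\asymp T/\sqrt p$, it is enough to show that
\begin{equation}\label{goal}
\sum_b\Big||\xi_b|-\frac t{Km^2}\Big|\le CKp^{1/4}
\end{equation}
with probability at least $1-C\exp(-cK/\sqrt p)$.

A \emph{switch phase} lasts from an arrival at a switch site until the next arrival at a work site. It is followed by a \emph{work phase}, which lasts until the next arrival at a switch site. Given the past, the duration of a phase has mean $(1+O(l/m))m^2/8$ and an exponential tail on the scale $m^2$. Let $R=\lfloor4t/m^2\rfloor\le CK\sqrt p$. By Bernstein's inequality for martingales, the number of pairs of phases completed by time $t$ is $R+O(K)$, except with probability $C\exp(-cK/\sqrt p)$.

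A switch phase multiplies $q_y$ by an element of $Q$. Apart from powers of $\tau$, a work phase multiplies the lamp by an element $\chi^Z\gamma^\epsilon$. Taking $Z$ modulo $N$, we regard it as an element of the dihedral group of order $2N$. We claim that, given the past, each of these elements is within $CT^{-\zeta}$ of uniform in total variation.

Indeed, $l/m\le T^{-2\zeta}$. So by the gambler's ruin formula, with probability $1-O(T^{-\zeta})$ the phase contains $T^\zeta$ round trips between its two sites. With probability $1-O(T^{-\zeta})$, a positive fraction of these trips include a holding time of at least 1 at each site. Given the path of the lamplighter, the factors applied at the two sites are independent walks on the corresponding cyclic subgroups. Each trip with such holding times contracts mean-zero functions in $\ell^2$ by a factor $1-cg$, where $g$ is the spectral gap. This is because the loss in the squared norm under the two successive averages bounds a constant multiple of both Dirichlet forms. Here $g\ge c$ for $Q$, and $g\ge c/N^2\ge cT^{-8\eta}$ for the dihedral group. Both groups have order at most $T^2$, and the claim follows.

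Thus, given the past, the vector $Zq_y\chi$ added to $v_y$ modulo $N$ by a pair of phases is within $CT^{-\zeta}$ of the following law: choose one of the $KM$ coordinates uniformly, and put there a uniform residue modulo $N$. Couple these vectors successively with independent ones having exactly this law. Except with probability $e^{-cK}$, at most $K$ of the first $R+O(K)$ couplings fail. Changing one vector changes the left side of (\ref{goal}) by at most 1. So it suffices to prove (\ref{goal}) for a sum of $R$ independent vectors.

In that case a block receives a Binomial$(R,1/K)$ number of terms. After division by $N$, each term has norm $|\cdot|$ at most $1/2$, with mean $1/4$. The norms add unless two terms fall in the same coordinate, and the expected number of such pairs in the block is at most $(R/K)^2/M$. Hence
$$E\big||\xi_b|-R/(4K)\big|\le\sqrt{R/K}+(R/K)^2/M\le Cp^{1/4}.$$
The bounded differences inequality now gives (\ref{goal}), except with probability $e^{-cK}$.
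\end{proof}

Suppose that a word $w$ equals $X_t$ in $G$. In each block, the lamps of $w$ and $X_t$ differ by an element of $N\Lambda$. By Lemma \ref{lattice}(a) and subadditivity,
$$N\varphi\big(v_{y,b}(X_t)/N\big)\le\|u_{y,b}(w)\|+\|v_{y,b}(w)\|+\|u_{y,b}(X_t)\|+N .$$
Sum over $y$ and $b$. By Lemma \ref{cross}, the terms involving $w$ add up to at most $m/(m-k)$ times the length of $w$, plus $2m$. Take $x=O(\log T)$ in that lemma, and note that $t/m\le2\lambda t/N$ and $m\log T\le mKN$. On the events of Lemmas \ref{cross} and \ref{clock} we obtain, for $t\le\Theta T$,
\begin{equation}\label{lower}
D_t\ge F(t)-C\lambda Tp^{-1/4}.
\end{equation}

\subsection{Proof of the upper bound}

The next two lemmas are also needed for Theorem \ref{infinite}. We therefore allow either a single level, or a sequence of levels with $T_j=2^{j/\eta}$, $j\ge j_0$, all driven by the same word. In the second case $k_j=2^j$ and $l_j=2^{j/\zeta}$. A word is \emph{closed} if it returns the lamplighter to its starting point in $\Zz$.

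\begin{lemma}\label{switch}
Suppose that the lamplighter is at the $\alpha$-site $z$ of a lamp of level $j$. For each $h\in Q_j$ there is a closed word of length at most $Ck_j\log T_j$ that multiplies this lamp by $h$ and changes no other lamp of any level.
\end{lemma}

\begin{proof}
Spell a balanced word for $h$ by applying its letters $\alpha$ at $z$ and its letters $\beta^{\pm1}$ at $z+k_j$, and return to $z$. The edge of the chosen lamp is not crossed. A lamp that receives none of these letters is unchanged, because its crossings cancel.

At a level $i\ne j$ the two kinds of letters go to different lamps, because $2\min(k_i,k_j)$ divides $m_i$ but not $k_j-k_i$. The $Q$-component of each of these two lamps returns to its initial value, and it changes at only one integer site. The path between two consecutive changes is closed. The parts before the first change and after the last one together form a closed path, traveled with the same $Q$-component. So the crossings cancel for these lamps as well.
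\end{proof}

We call such a word a \emph{switch}. In the following bound it matters that the first term has coefficient 1, and is a maximum over the levels.

\begin{lemma}\label{trip}
For finitely many levels $j$ and all $y$, let $(u_{j,y},v_{j,y})\in\mathcal A_j$ be such that $\|u_{j,y}\|$ and $\|v_{j,y}\|$ are even. Suppose that
$$|\supp u_{j,y}|\le A_j,\qquad|\supp v_{j,y}|\le B_j,\qquad\|v_{j,y}\|_\infty\le\mu_j,$$
where $A_j,B_j,\mu_j\ge1$. Then there is a closed word that produces the lamps $(u_{j,y},v_{j,y},1)$, leaves all other levels trivial, and has length at most
\begin{equation}\label{cost}
\max_{j,y}m_j\|u_{j,y}\|+C\sum_jm_j\big((A_j+B_j)k_j\log T_j+B_j\mu_j\big).
\end{equation}
\end{lemma}

\begin{proof}
Consider a trip $s^Ss^{-S}$ with switches inserted. The $\alpha$-sites of a lamp cut out at least $\lfloor S/m\rfloor-1$ \emph{stretches} of length $m$ in $[0,S]$. Each contains one edge of the lamp and one pair of its work sites. With switches we can give $q_y$ any value $h$ on a stretch on the way out and any value $h'$ on the way back, and keep $q_y=1$ outside the stretches we use. Such a stretch adds $h\tau-h'\tau$ to $u_y$, and this can be any sum of two units of type $u$. A run of consecutive stretches with the same $(h,h')$ needs only $O(1)$ switches.

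We first produce the vectors $v$, one level at a time. Write $v_y$ as a sum of $\|v_y\|$ units, list equal units together, and pair them off in order. This expresses $v_y$ as a sum of at most $2B$ terms $n(h\chi-h'\chi)$ with $n\le\mu$. Take $S=(2B+2)m$ and give each term its own stretch.

On the way out, insert a closed word at each multiple $z<S$ of $l$. It sweeps $[z,z+2l]$ at most $\mu$ times, and applies the appropriate power $(\gamma'\gamma)^n=\chi^n$ to each lamp whose $\gamma$-site is in $[z,z+l)$. Insert the inverse word at $z$ on the way back. The stretch then adds $n(h\chi-h'\chi)$ to $v_y$. If the switches are deleted, the whole trip has the form $ww^{-1}$, so by Lemma \ref{switch} it is trivial at all other levels. Its length is at most $CmB(\mu+k\log T)$. It also adds to $u_y$ a vector $u'_y$ whose norm is even and at most $4B$.

We now produce the vectors $u_{j,y}-u'_{j,y}$ at all levels in a single trip. Each is a sum of at most $\|u_{j,y}\|/2+2B_j$ pairs of units, which fall into $O(A_j+B_j)$ runs. So we can take $S=\max_{j,y}m_j(\|u_{j,y}\|/2+2B_j+1)$. The length of this trip is $2S$ plus the total length of the switches, and (\ref{cost}) follows.
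\end{proof}

Before using Lemma \ref{trip} we will usually \emph{round} the vectors. This means applying Lemma \ref{lattice}(b) in each block to replace $(u,v)$ by a vector $(u^*,v^*)$, congruent to it modulo $N\Lambda\otimes\Zz^K$, such that
\begin{equation}\label{round}
m\|u^*\|\le m\|u\|+mN\sum_b\varphi(v_b/N)+3mKN,\qquad\|v^*\|_\infty\le N/M .
\end{equation}
Rounding preserves the parity of both norms. For rounded vectors we take $A=K|I|$, $B=KM$ and $\mu=N/M$. By (\ref{slow}) and (\ref{par}), the level then contributes at most $CmKN\le C\lambda T/\sqrt p$ to the sum in (\ref{cost}).

\begin{proof}[Proof that (ii) implies (iii)]
Consider a single level and $t\le\Theta T$. Assume the events of Lemma \ref{clock}, and of Lemma \ref{cross} with $x=\log T$.

Define a word $W$ as follows. The lamplighter walks to the point of $[2m,4m)$ that is congruent modulo $2m$ to the endpoint of $X_t$. On the first lap it applies $\gamma'$ to those lamps that receive an odd number of letters $\gamma'$ in $X_t$. On the second lap it uses switches to make $q_y(W)=q_y(X_t)$. The length of $W$ is at most $Cmk\log T$. Also $\|u_y(W)\|\le4$ and $v_y(W)\in\{0,\chi\}$.

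The differences $u_y(X_t)-u_y(W)$ and $v_y(X_t)-v_y(W)$ have even norms. Round them, and let $Y$ be the word given by Lemma \ref{trip}. Then $YW=X_t$ in $G$. By (\ref{read}), (\ref{cost}) and (\ref{round}), the length of $YW$ is at most $F(t)+C\lambda Tp^{-1/4}$. Together with (\ref{lower}), this gives
\begin{equation}\label{one}
P\big(|D_t-F(t)|>C\lambda Tp^{-1/4}\big)\le2/T\quad\hbox{for }t\le\Theta T .
\end{equation}

Take $3\zeta<\delta$, and let $g$ be a metric transform with Lipschitz constant at most $\lambda_0>0$. For large $n$, the choices $T=T_n$, $F(t)=L_ng(t/T_n)$ and $\lambda=\lambda_0L_n/T_n$ satisfy (\ref{range}). By (\ref{one}), $D^n_{tT_n}/L_n\to_pg(t)$, uniformly for $t\le\Theta$. Finally, let $g$ run through the sequence of Lemma \ref{baire} and let $\Theta\to\infty$, both sufficiently slowly with $n$. The resulting graphs have profile $f$.
\end{proof}

\section{Random walk on an infinite group}

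Let $f$ be as in Theorem \ref{infinite}. Choose $\zeta$ so small that $1/2+6\zeta<a$ and $a'<1-3\zeta$. Constants may now depend on $f$ and $\zeta$.

\subsection{Proof of the lower bound}

Let $T_j=2^{j/\eta}$ and $\kappa=2+2^{1/\eta}$, and define
$$\lambda_j=\frac{f(T_j)\log p(T_j)}{T_j},\qquad F_j=\min\big(f^{(\lambda_j)},\kappa f(T_j)\big).$$
Then $F_j\le f$ is a $\lambda_j$-Lipschitz metric transform, and (\ref{range}) holds for $j\ge j_0$ if $j_0$ is large. By (\ref{growth}) we can fix $\Theta\ge2^{1/\eta}$ such that
\begin{equation}\label{cap}
\sup F_j\le f(t)\quad\hbox{whenever }t\ge\Theta T_j .
\end{equation}
Let $G_j$ be the group of level $j$. Identify two words if they end at the same integer and are equal in every $G_j$. This defines an infinite subgroup of $\Zz\times\prod_jG_j$, with a Cayley graph of degree 7.

Let $T_j\le t<T_{j+1}$. By (\ref{span}) we have $f(t)\le\kappa f(T_j)$, and then (\ref{tri}) gives
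$$f(t)-F_j(t)\le\sup_{x\ge0}\{f(x)-\lambda_jx\}.$$
Fix $\eps\in(0,1)$. By (\ref{span}) with $s=\eps T_j$, the supremum is at most $2f(\eps T_j)\le C\eps^af(t)$ for large $j$. So $F_j(t)=(1-o(1))f(t)$. The distance in our group is at least the distance in its quotient $G_j$. Thus (\ref{lower}) shows that $D_t\ge(1-o(1))f(t)$ with probability $1-O(t^{-2})$.

\subsection{Proof of the upper bound}

We must now match $X_t$ at infinitely many levels. The next lemma leaves only finitely many of them to be corrected. Given a large integer $\rho$, call level $j$ \emph{short} if $m_j\le100\rho$, and \emph{long} otherwise.

\begin{lemma}\label{first}
Let $X$ be a word whose lamplighter stays in $[-\rho,\rho]$. There is a word $W$ of length at most $C\rho^{1+4\zeta}$, with the same endpoint, that equals $X$ in $G_j$ for every long level. At each short level, $q_y(W)=q_y(X)$, the vector $v_y(W)$ is a multiple of $\chi$, and $u_y(X)-u_y(W)$ and $v_y(X)-v_y(W)$ have even norms.
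\end{lemma}

\begin{proof}
We use the following \emph{sweeping} procedure at a level $j$, either for the pair of letters $(\alpha,\beta)$ with $g_j=k_j$, or for $(\gamma,\gamma')$ with $g_j=l_j$. Suppose that $g_j\le2\rho$. Suppose we are given balanced words $w_z$ of length at most $n$, indexed by sites $z=O(\rho)$ that are distinct modulo $m_j$. Split the sites into two classes according to the parity of $\lfloor z/g_j\rfloor$. For each class in turn, spell all the words $w_z$ in $n$ sweeps, applying the first letter of the pair at $z$ and the second at $z+g_j$. This takes $O(n\rho)$ steps, and delivers each $w_z$ to its lamp at level $j$.

While one class is being treated, no lamp of a level $i>j$ receives both kinds of letters. Otherwise $z'+g_j\equiv z+g_i\pmod{m_i}$ for some $z,z'$ in the class. This implies $z'+g_j\equiv z\pmod{2g_j}$, which is impossible. So at all higher levels the letters received by each lamp multiply to the identity, apart from the factors $\tau^{\pm1}$.

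The word $W$ will stay in $[-5\rho,5\rho]$. No lamp of a long level has both a work site and a switch site in this interval, or two sites of the same letter.

\emph{Step 1.} At each integer of $[-\rho,\rho]$, apply $\gamma$ and $\gamma'$ as many times modulo 2 as $X$ does. At a lamp of a long level, the products of these letters in the two words differ by a balanced word, that is, by an even power of $\chi$. The difference is trivial unless both work sites lie in $[-\rho,\rho]$, which requires $l_j\le2\rho$. Reduce the exponents modulo $N_j$, and correct the differences by sweeping, going through the long levels with $l_j\le2\rho$ in decreasing order. The sweeps stay in $[-\rho,\rho]$ and preserve the parities at each integer, so this description of the differences remains valid throughout. Since $N_j\asymp l_j^{4\zeta}$, the cost is $O(\rho^{1+4\zeta})$.

\emph{Step 2.} At each integer of $[-\rho,\rho]$, apply $\alpha$ and $\beta$ with the same exponent sums as $X$, modulo 2 and 3. A level with $k_j>2\rho$ is long, and each of its lamps has at most one switch site in $[-\rho,\rho]$. So its $Q$-components are now correct.

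Treat the other levels, short or long, in decreasing order. At level $j$, a lamp can have the wrong $Q$-component only if it has a switch site in the interval used so far. Enlarge this interval by $k_j$ on each side. It then contains a pair $z,z+k_j$ of switch sites of each such lamp, and we correct these lamps by sweeping with balanced words of length $O(\log\rho)$. The total enlargement on each side is at most $4\rho$, and the cost is $O(\rho\log^2\rho)$.

Finally, move to the endpoint of $X$. At a long level, a lamp whose edge is crossed receives no letter $\alpha$ or $\beta$. Its factors $\tau^{\pm1}$ commute with its other factors, and their product is determined by the endpoint. So $W=X$ at the long levels. At the short levels $v_y(W)$ is a multiple of $\chi$, because all the letters $\gamma'$ precede all the letters $\alpha,\beta$. The parity claims hold because the two words have the same endpoint, and the same number of letters $\gamma'$ modulo 2 at each integer.
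\end{proof}

\begin{proof}[Proof of Theorem \ref{infinite}]
Put $\rho=\lceil t^{1/2+\zeta}\rceil$ and $p=p(t)$. The choice of $\zeta$ gives
\begin{equation}\label{negl}
\rho^{1+8\zeta}\log t=o(f(t)).
\end{equation}
A short level $i$ has $T_i\le t^{1/\zeta}$ and $N_i\le C\rho^{4\zeta}$. So there are $O(\log t)$ short levels, and by (\ref{slow}), $p(T_i)\asymp p$ for those with $T_i\ge t^{1-\eta}$. With probability $1-O(t^{-2})$ the following all hold:
\begin{itemize}
\item the lamplighter stays in $[-\rho,\rho]$ up to time $t$;
\item the bound of Lemma \ref{cross} holds with $x=3\log t$ at all short levels;
\item (\ref{read}) holds at all short levels with $t\le\Theta T_i$.
\end{itemize}
Assume this, and apply Lemma \ref{first} to $X_t$. At a short level $i$, let $(u_y,v_y)$ be the difference between the vectors of $X_t$ and $W$. By Lemma \ref{cross},
$$E_i:=m_i\max_y\big(\|u_y\|+|\supp v_y|+1\big)\le C(t/m_i+\rho^{1+4\zeta}).$$
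We replace these differences by congruent vectors and apply Lemma \ref{trip} to all the short levels together. This gives a word $Y$ with $YW=X_t$. The replacement depends on the size of $T_i$.

\emph{Early levels: $T_i<t^{1-\eta}$.} Reduce every coordinate modulo $d_iN_i$. By (\ref{slow}), the contribution of the level to either term of (\ref{cost}) is at most $Cm_iK_iN_i\log t\le Cf(T_i)\log t$. By (\ref{growth}), the sum over these levels is at most $Ct^{-a\eta}f(t)\log t=o(f(t))$.

\emph{Late levels: $T_i>p^{1/8}t$.} Reduce the coordinates of $v_y$ modulo $N_i$, and take $A_i=B_i=E_i/m_i$ and $\mu_i=N_i$. The contribution to either term of (\ref{cost}) is at most $CN_iE_i\le C(\lambda_it+\rho^{1+8\zeta})$. By (\ref{growth}),
$$\lambda_it\le C(t/T_i)^{1-a'}f(t)\log p .$$
These terms add up to at most $Cp^{-(1-a')/8}f(t)\log p$. With (\ref{negl}), the total is $o(f(t))$.

\emph{Intermediate levels: $t^{1-\eta}\le T_i\le p^{1/8}t$.} Round the vectors. Since $v_y$ differs from $v_y(X_t)$ in at most one coordinate, (\ref{round}) gives
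$$m_i\|u^*_y\|\le f(t)+E_i+C\lambda_iT_ip^{-1/4}.$$
Here we used (\ref{read}) and $F_i\le f$ if $t\le\Theta T_i$, and (\ref{cap}) otherwise. The contribution to the sum in (\ref{cost}) is at most $C\lambda_iT_ip^{-1/2}$. Summing over the intermediate levels,
$$\sum_i\lambda_iT_ip^{-1/4}\le Cp^{-1/4}f(p^{1/8}t)\log p\le Cp^{-1/8}f(t)\log p .$$
Also $t/m_i\le2\lambda_it/N_i\le Ct^{-2\eta}f(t)$, so $\sum_iE_i=o(f(t))$.

The first term of (\ref{cost}) is a maximum, so the main term $f(t)$ is paid only once. Hence $YW$ has length at most $(1+o(1))f(t)$. Together with the lower bound, this shows that $|D_t/f(t)-1|=o(1)$ outside an event of probability $O(t^{-2})$. The distance $D_t$ is at most the number of jumps of the walk, so by the Cauchy--Schwarz inequality that event contributes $O(1)$ to $ED_t$. The convergence therefore holds in $L^1$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{av} G. Amir and B. Vir\'ag (2017). Speed exponents of random walks on groups. \emph{Int. Math. Res. Not.} arXiv:1203.6226.

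\bibitem{bd1} N. Berestycki and R. Durrett (2006). A phase transition in the random transposition random walk. \emph{Probab. Theory Related Fields}, 136, 203--233.

\bibitem{bd2} N. Berestycki and R. Durrett (2006). Limiting behavior of the distance of a random walk. Preprint, arXiv, April 2006.

\bibitem{blps} N. Berestycki, E. Lubetzky, Y. Peres and A. Sly (2018). Random walks on the random graph. \emph{Ann. Probab.}, 46, 456--490.

\bibitem{br} J. Brieussel (2015). About the speed of random walks on solvable groups. arXiv:1505.03294.

\bibitem{bz} J. Brieussel and T. Zheng (2021). Speed of random walks, isoperimetry and compression of finitely generated groups. \emph{Ann. of Math.}, 193, 1--105.

\bibitem{cor} P. Corazza (1999). Introduction to metric-preserving functions. \emph{Amer. Math. Monthly}, 106, 309--323.

\bibitem{ersch} A. Erschler (2003). On drift and entropy growth for random walks on groups. \emph{Ann. Probab.}, 31, 1193--1204.

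\bibitem{ez} A. Erschler and T. Zheng (2020). Law of large numbers for the drift of two-dimensional wreath product. arXiv:2011.07628.

\bibitem{lp} E. Lubetzky and Y. Peres (2016). Cutoff on all Ramanujan graphs. \emph{Geom. Funct. Anal.}, 26, 1190--1216.

\bibitem{lub} A. Lubotzky (1994). \emph{Discrete Groups, Expanding Graphs and Invariant Measures}. Birkh\"auser, Basel.

\bibitem{oo} A. Olshanskii and D. Osin (2013). A quasi-isometric embedding theorem for groups. \emph{Duke Math. J.}, 162, 1621--1648.

\end{thebibliography}
\end{document}
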